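\documentclass[draftcls,onecolumn,12pt]{IEEEtran}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Xc}{{\cal X}}
\newcommand{\Yc}{{\cal Y}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\xv}{{\boldsymbol x}}
\newcommand{\yv}{{\boldsymbol y}}
\newcommand{\Xm}{{\boldsymbol X}}
\newcommand{\Ym}{{\boldsymbol Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\snr}{{\sf snr}}
\newcommand{\Cq}{{\sf C}_q}
\newcommand{\Cinf}{{\sf C}_q^{\infty}}
\newcommand{\Cbar}{\overline{\sf C}}
\newcommand{\Igmi}{I_{\rm gmi}}
\newcommand{\Tk}{{T\cup\{k\}}}
\newcommand{\pmin}{p_{\min}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eqdef}{\stackrel{\Delta}{=}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}

\title{The Capacity of the BICM Decoder:\\ A Strong Converse for Mismatched Decoding}
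\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the largest rate achievable with the bit-metric decoder of bit-interleaved coded modulation (BICM). Martinez {\em et al.} proved that the BICM capacity is achievable with this decoder and equals its generalized mutual information. We show that on Gaussian and fading channels, for any constellation and labeling, the capacity of the decoder is the limit of the normalized generalized mutual information over blocks of symbols, and that above this limit the error probability tends to one. The argument applies to general mismatched decoders. It proves the product-space conjecture of Csisz\'ar and Narayan, together with the strong converse, for every integrable additive metric on a finite-input channel whose output laws have common support. For discrete memoryless channels with zero transitions, it proves the same for every rational metric, for every real metric when the input is binary, and for almost every real metric in general. We also show that the mismatch $\epsilon$-capacity of a discrete memoryless channel never depends on $\epsilon$. The proofs shorten a given code in a small fraction of its positions so as to create a decoding margin. On channels with zero transitions, the conjecture remains open for a null set of irrational metrics and for additive metrics that take infinite values.
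\end{abstract}

\section{Introduction}

The bit-interleaved coded modulation (BICM) receiver of Zehavi \cite{zehavi} computes one metric per label bit and decodes as though the bits of a symbol were independent. Caire {\em et al.} \cite{caire} modeled it by parallel binary channels and defined the BICM capacity $\sum_j I(B_j;Y)$. Martinez {\em et al.} \cite{mgcw} treated the receiver as a mismatched decoder. Their main theorem states that the BICM capacity is achievable without an infinite interleaver, and they identified this rate with the generalized mutual information (GMI) of the decoder.

That theorem has no converse, and the same decoder supports higher rates. Improvements have come from shaping \cite{shaping,bocherer} and from the LM rate of constant-composition codes \cite{mpag}. For general mismatched decoders, the LM rate \cite{hui,ck,ganti} is in turn exceeded by coding over blocks of symbols \cite{cn} and by multiuser ensembles \cite{lapidoth,smg}, even for binary inputs \cite{counter}. The single-letter upper bounds \cite{kg,sbmulti} do not meet these rates in general. An information-spectrum formula for the mismatch capacity, and a condition for the strong converse in the same terms, are given in \cite{sbgeneral}. The monograph \cite{survey} surveys the subject.

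Csisz\'ar and Narayan \cite{cn} conjectured in 1995 that the LM rate over blocks of growing length converges to the mismatch capacity, and proved this for erasures-only metrics. The closest work to ours is that of Somekh-Baruch \cite{sbconverse}. She showed that the limit is the capacity of a decoder which requires a constant margin and that, for rational metrics, it bounds the rate of length-$N$ codes with error probability $o(1/N)$. Molina and Guill\'en i F\`abregas \cite{molina} recently proved the analogous conjecture for stochastic decoding. For the usual maximum-metric decoder the conjecture has remained open; see \cite{scarlett} for a recent account.

In this paper we prove the conjecture for a class of channels and metrics that includes BICM on Gaussian and fading channels. We need no margin and no assumption on the decay of the error probability, which only has to stay bounded away from one. The main step is to show that a margin can be obtained at a negligible cost in rate. If all codewords agree in some position, the noise in that position has no effect on the decoder. For each codeword we greedily select a small set of positions whose noise is most harmful, and we then pass to a large subcode whose words have the same set and agree on it. The greedy selection is borrowed from the construction of influential coalitions by Kahn, Kalai and Linial \cite{kkl}. Fixing a few symbols of a code is also the basis of the wringing technique \cite{ahlswede}, where it serves to reduce dependence between inputs.

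Section~\ref{sec:model} sets up the model and the shortening operation. Section~\ref{sec:common} proves the capacity formula and the strong converse for channels with common support, and applies them to BICM. Section~\ref{sec:zeros} deals with discrete channels with zero transitions, for which we show that the $\epsilon$-capacity is constant and prove the formula for rational metrics, for binary inputs and for almost every metric. Section~\ref{sec:conclusions} states what remains open.

\section{Channel Model and Shortened Codes}
\label{sec:model}

\subsection{Channel Model}

The input alphabet $\Xc$ has $M\geq2$ symbols and the output alphabet $\Yc$ is arbitrary. The channel is memoryless with transition density $p(y|x)$. We write $\PP_a$ and $\EE_a$ for probability and expectation over one output $Y$ when the input is $a$. Logarithms are natural and $t^+=\max\{t,0\}$.

A code $\Cc$ of length $N$ is a list of words in $\Xc^N$. The decoder selects the codeword that maximizes $q(\xv,\yv)=\prod_{k=1}^Nq(x_k,y_k)$, where $0<q(x,y)<\infty$, and ties count as errors. We call $\log q$ the additive metric, and put
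\begin{equation}
\Delta_{ab}(y)\eqdef\log\frac{q(b,y)}{q(a,y)},\qquad \Lambda(y)\eqdef\max_{a,b}|\Delta_{ab}(y)|.
\end{equation}
Throughout, we assume that
\begin{equation}\label{eq:integrable}
\EE_a[\Lambda(Y)]<\infty\quad\text{for all }a\in\Xc,
\end{equation}
which is automatic when $\Yc$ is finite. For $0<\epsilon<1$, let $A(N,\epsilon)$ be the largest size of a code of length $N$ with average error probability at most $\epsilon$. The $\epsilon$-capacity and the mismatch capacity are
\begin{equation}
\Cq(\epsilon)\eqdef\liminf_{N\to\infty}\frac1N\log A(N,\epsilon),\qquad \Cq\eqdef\lim_{\epsilon\downarrow0}\Cq(\epsilon).
\end{equation}

In BICM we have $M=2^m$, and each symbol $x$ carries a label $b_1(x),\dotsc,b_m(x)$. The metric is $q(x,y)=\prod_{j=1}^mq_j(b_j(x),y)$, where the bit metrics are either exact or max-log,
\begin{equation}\label{eq:bitmetrics}
q_j(b,y)=\sum_{x:\,b_j(x)=b}p(y|x)\qquad\text{or}\qquad q_j(b,y)=\max_{x:\,b_j(x)=b}p(y|x).
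\end{equation}
The interleaver and the labeling are bijections. Every code in $\Xc^N$ therefore arises from a binary code, not necessarily linear, and $\Cq$ is the largest rate achievable by any BICM scheme with this decoder.

\subsection{Multi-Letter Achievable Rates}

For a distribution $P$ on $\Xc^N$ and $s>0$, let
\begin{equation}
\imath(\xv,\yv)\eqdef\log\frac{q(\xv,\yv)^s}{\sum_{\xv'}P(\xv')q(\xv',\yv)^s},\qquad \Igmi^{(N)}\eqdef\sup_{P,\,s}\EE[\imath(\Xm,\Ym)],
\end{equation}
where $\Xm\sim P$ and $\Ym$ is the channel output. We define
\begin{equation}
\Cinf\eqdef\sup_N\frac1N\Igmi^{(N)}=\lim_{N\to\infty}\frac1N\Igmi^{(N)}.
\end{equation}
The supremum is a limit because we may concatenate independent copies of one block and pad with a fixed symbol. For the exact bit metrics, the choice $N=1$, $s=1$ and uniform $P$ gives the BICM capacity \cite{mgcw}.

The rate $\Cinf$ is achievable by the usual argument \cite{kaplan,ganti}. If each codeword consists of $n$ independent blocks drawn from $P$, the union bound and Markov's inequality bound the mean error probability by $\PP[\sum_{i=1}^n\imath(\Xm_i,\Ym_i)\leq\log|\Cc|+t]+e^{-t}$ for any $t>0$. Since $|\imath|\leq s\sum_k\Lambda(y_k)$, the law of large numbers applies, and
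\begin{equation}\label{eq:direct}
\Cq\geq\Cinf.
\end{equation}
The LM rate is achievable and is no smaller than the GMI \cite{ganti}. Hence $\Cq=\Cinf$ implies the Csisz\'ar--Narayan conjecture for the given channel and metric.

\subsection{Shortening}

Fix a code $\Cc$ and a transmitted word $\xv\in\Cc$, and let $\Ym$ be the output. For $T\subseteq\{1,\dotsc,N\}$, the advantage of the best competitor that agrees with $\xv$ on $T$ is
\begin{equation}\label{eq:gT}
g_T(\yv)\eqdef\max_{\xv'\in\Cc\setminus\{\xv\}:\ \xv'_T=\xv_T}\ \sum_{k=1}^N\Delta_{x_kx'_k}(y_k),
\end{equation}
with $g_T=-\infty$ if there is no such word. Decoding is correct exactly when $g_\emptyset(\Ym)<0$. Since $\Delta_{aa}=0$, we have the property on which all our converses rest:
\begin{equation}\label{eq:key}
g_\Tk\leq g_T,\qquad\text{and $g_\Tk(\yv)$ does not depend on $y_k$.}
\end{equation}

For $0<\gamma\leq\frac12$ let $\nu(\gamma)\eqdef H_2(\gamma)+\gamma\log M$, where $H_2$ is the binary entropy. Then $\nu(\gamma)\to0$ as $\gamma\to0$, and
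\begin{equation}\label{eq:count}
\sum_{j\leq\gamma N}\binom NjM^j\leq e^{N\nu(\gamma)}.
\end{equation}

\begin{lemma}\label{lem:expurgate}
Let $\Cc$ have average error probability at most $\epsilon<1$, and put $\kappa=1-\sqrt\epsilon$. Then $\Cc$ has a subcode of at least $\kappa(N+1)^{-M}|\Cc|$ distinct words of a common composition, each decoded correctly with probability at least $\kappa$.
\end{lemma}

\begin{IEEEproof}
By Markov's inequality, at least $\kappa|\Cc|$ words have error probability at most $\sqrt\epsilon$. They are distinct, because a repeated word always ties. Keep those of the most frequent composition. Deleting words cannot increase the error probability of the remaining ones.
\end{IEEEproof}

\begin{lemma}\label{lem:shorten}
Let $\Cc$ consist of distinct words, and assign to each $\xv\in\Cc$ a set $T(\xv)$ of size at most $\gamma N$. There is a subcode $\Cc'$ with $|\Cc'|\geq e^{-N\nu(\gamma)}|\Cc|$ in which the advantage of every competitor over $\xv\in\Cc'$ is at most $g_{T(\xv)}$. If, in addition, $\eta,\beta>0$ are such that
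\begin{equation}\label{eq:hinge}
\EE\bigl[(g_{T(\xv)}(\Ym)+\eta)^+\bigr]\leq\beta\eta
\end{equation}
for every transmitted word $\xv$, then
\begin{equation}\label{eq:ratebound}
\frac1N\log|\Cc|\leq\Cinf+\nu(\gamma)+\beta\log M+\frac{\log2}N.
\end{equation}
\end{lemma}

\begin{IEEEproof}
By \eqref{eq:count}, the pair $(T(\xv),\xv_{T(\xv)})$ takes at most $e^{N\nu(\gamma)}$ values. Let $\Cc'$ consist of the words with the most frequent value. They have the same set $T$ and agree on it, which proves the first claim.

Now take $P$ uniform on $\Cc'$ and $s=N\log M/\eta$. For $\xv\in\Cc'$,
\begin{equation}
\sum_{\xv'\in\Cc'}\frac{q(\xv',\yv)^s}{q(\xv,\yv)^s}\leq1+M^Ne^{sg_T(\yv)}\leq2e^{s(g_T(\yv)+\eta)^+}.
\end{equation}
Taking logarithms and expectations gives $N\Cinf\geq\Igmi^{(N)}\geq\log|\Cc'|-\log2-s\beta\eta$, and \eqref{eq:ratebound} follows.
\end{IEEEproof}

The passage from a margin to a multi-letter rate is in the spirit of \cite{sbconverse}. Our task is to find sets $T(\xv)$ that satisfy \eqref{eq:hinge} with small $\gamma$ and $\beta$.

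We use two standard inequalities for a square-integrable function $f$ of $N$ independent variables \cite[Ths.~3.1 and 6.2]{blm}. The Efron--Stein inequality states that
\begin{equation}\label{eq:es}
\Var f\leq\sum_{k=1}^N\EE\bigl[(f-f^{(k)})^2\bigr]
\end{equation}
for any functions $f^{(k)}$ such that $f^{(k)}$ does not depend on the $k$-th variable. If changing one variable changes $f$ by at most $2L$, then \eqref{eq:es} gives $\Var f\leq NL^2$, and McDiarmid's inequality gives
\begin{equation}\label{eq:mcd}
\PP\bigl[f\leq\EE[f]-u\bigr]\leq e^{-u^2/(2NL^2)},\qquad u>0.
\end{equation}

\section{Capacity of the BICM Decoder: Channels with Common Support}
\label{sec:common}

We say that the channel has {\em common support} if the laws $\PP_a$, $a\in\Xc$, have the same null sets. For such channels we show that shortening creates a margin proportional to the block length.

\begin{theorem}\label{th:common}
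For a channel with common support and a metric satisfying \eqref{eq:integrable},
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1N\log A(N,\epsilon)=\Cinf\qquad\text{for every }0<\epsilon<1.
\end{equation}
If $\Lambda$ is bounded, then for every $R>\Cinf$ there is $\xi>0$ such that all sufficiently long codes of rate at least $R$ are decoded correctly with probability less than $e^{-\xi N}$.
\end{theorem}

\begin{IEEEproof}
By \eqref{eq:direct}, only the upper bound is needed.

{\em Step 1: centering the metric.} Fix $a_0\in\Xc$ and put
\begin{equation}
\phi(a)=\EE_{a_0}[\Delta_{a_0a}(Y)],\qquad \tilde\Delta_{ab}=\Delta_{ab}-\phi(b)+\phi(a).
\end{equation}
Then $\EE_{a_0}[\tilde\Delta_{ab}(Y)]=0$. For words of the same composition, the sum in \eqref{eq:gT} is unchanged when $\Delta$ is replaced by $\tilde\Delta$.

Write $a\sim b$ if $\tilde\Delta_{ab}=0$ almost surely. This is an equivalence relation, since $\tilde\Delta_{ab}+\tilde\Delta_{bb'}=\tilde\Delta_{ab'}$. If $a\not\sim b$, then $\tilde\Delta_{ab}$ is positive with positive probability under $\PP_{a_0}$, and hence under $\PP_a$. There are therefore constants $c>0$ and $0<w\leq1$ such that $\PP_a[\tilde\Delta_{ab}(Y)\geq c]\geq w$ whenever $a\not\sim b$. It follows that, for all $a,b$ and all real $t$,
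\begin{equation}\label{eq:gain}
\EE_a\bigl[(\tilde\Delta_{ab}(Y)-t)^+\bigr]\geq w\bigl(c\,\ind\{a\not\sim b\}-t\bigr).
\end{equation}

{\em Step 2: expurgation.} Fix $0<\gamma\leq\frac12$. Take a code $\Cc_0$ with error probability at most $\epsilon$, and apply Lemma~\ref{lem:expurgate}. Let $D(\xv,\xv')$ be the number of positions with $x_k\not\sim x'_k$. Two different words of the subcode cannot have $D=0$, since they would tie almost surely. A codeword $\xv'$ is thus determined by the positions where $x'_k\not\sim x_k$ and by its symbols there. By \eqref{eq:count}, at most $e^{N\nu(\gamma)}$ codewords satisfy $D(\xv,\xv')\leq\gamma N$ for a given $\xv$. Greedy selection now yields a constant-composition code $\Cc$ with
\begin{equation}\label{eq:size}
|\Cc|\geq\kappa(N+1)^{-M}e^{-N\nu(\gamma)}|\Cc_0|,
\end{equation}
in which $D(\xv,\xv')>\gamma N$ for all $\xv\neq\xv'$ and every word is decoded correctly with probability at least $\kappa$.

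Fix a transmitted word $\xv\in\Cc$, and put
\begin{equation}
\eta=\tfrac18wc\gamma^2N,\qquad f_T=(g_T+\eta)^+,\qquad u_T=\EE[f_T(\Ym)].
\end{equation}

{\em Step 3: concentration.} Let $\hat f_T$ be defined as $f_T$, with $\Delta_{ab}(y)$ replaced by zero when $\Lambda(y)>N^{1/4}$. Then $\Var\hat f_T\leq N^{3/2}$, and $|f_T-\hat f_T|\leq\sum_k\Lambda(Y_k)\ind\{\Lambda(Y_k)>N^{1/4}\}$. Consequently,
\begin{equation}\label{eq:omega}
\EE\bigl[|f_T-u_T|\bigr]\leq\omega_N\eqdef N^{3/4}+2N\max_a\EE_a\bigl[\Lambda\,\ind\{\Lambda>N^{1/4}\}\bigr],
\end{equation}
and $\omega_N=o(N)$ by \eqref{eq:integrable}. We have $f_\emptyset<\eta$ with probability at least $\kappa$, so $\kappa(u_\emptyset-\eta)\leq\omega_N$. For all large $N$, uniformly in the code and in $\xv$, this gives
\begin{equation}\label{eq:start}
u_\emptyset\leq2\eta.
\end{equation}
By \eqref{eq:key} we then have $u_T\leq2\eta\leq c\gamma N/4$ for every $T$.

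{\em Step 4: the effect of fixing one more position.} Let $\Ym^{(k)}$ be obtained from $\Ym$ by replacing $Y_k$ with an independent copy $Y'_k$. When $f_T(\Ym)>0$, let $\xv'$ be the first word that attains the maximum in $g_T(\Ym)$; it is a function of $\Ym$. Using this same word as a competitor at $\Ym^{(k)}$ gives
\begin{equation}
f_T(\Ym^{(k)})\geq f_T(\Ym)+\tilde\Delta_{x_kx'_k}(Y'_k)-\tilde\Delta_{x_kx'_k}(Y_k).
\end{equation}
On the other hand, \eqref{eq:key} gives $f_\Tk(\Ym^{(k)})=f_\Tk(\Ym)\leq f_T(\Ym)$. Since $f_T-f_\Tk$ is nonnegative everywhere, we obtain
\begin{equation}
f_T(\Ym^{(k)})-f_\Tk(\Ym^{(k)})\geq\ind\{f_T(\Ym)>0\}\bigl(\tilde\Delta_{x_kx'_k}(Y'_k)-\tilde\Delta_{x_kx'_k}(Y_k)\bigr)^+.
\end{equation}
The left side has mean $u_T-u_\Tk$, because $\Ym^{(k)}$ and $\Ym$ have the same law. On the right side we condition on $\Ym$ and apply \eqref{eq:gain} with $t=\tilde\Delta_{x_kx'_k}(Y_k)$. Summing over $k$,
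\begin{align}
\sum_{k=1}^N(u_T-u_\Tk)&\geq w\,\EE\bigl[\ind\{f_T>0\}\bigl(cD(\xv,\xv')-g_T\bigr)\bigr]\nonumber\\
&\geq w\bigl(c\gamma N\,\PP[f_T>0]-u_T\bigr).\label{eq:drop}
\end{align}

{\em Step 5: choice of $T$.} Suppose that $u_T>2\omega_N$. Then \eqref{eq:omega} gives $\PP[f_T=0]\leq\omega_N/u_T<\frac12$, so the right side of \eqref{eq:drop} is at least $wc\gamma N/4$. Adding a suitable position to $T$ therefore reduces $u_T$ by at least $wc\gamma/4$. Starting from $T=\emptyset$, this can happen at most $2\eta/(wc\gamma/4)=\gamma N$ times. We thus reach a set $T(\xv)$ of size at most $\gamma N$ with $u_{T(\xv)}\leq2\omega_N$.

Lemma~\ref{lem:shorten} applies with $\beta=2\omega_N/\eta=o(1)$. Together with \eqref{eq:size}, it gives
\begin{equation}\label{eq:final}
\frac1N\log|\Cc_0|\leq\Cinf+2\nu(\gamma)+\frac1N\log\frac1\kappa+o(1),
\end{equation}
where the last term depends only on $N$, $\gamma$, the channel and the metric. Letting $N\to\infty$ and then $\gamma\to0$ proves \eqref{eq:main}.

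Finally, let $\Lambda\leq L$ with $L>0$. Choose $\gamma$ and $\xi>0$ such that $2\nu(\gamma)+\xi<R-\Cinf$ and $\xi<(wc\gamma^2/8)^2/(2L^2)$. Suppose that $\Cc_0$ is decoded correctly with probability $1-\epsilon\geq e^{-\xi N}$, so that $\kappa\geq\frac12e^{-\xi N}$. If \eqref{eq:start} failed, \eqref{eq:mcd} would give $\kappa\leq e^{-\eta^2/(2NL^2)}$, which is false for large $N$. Hence \eqref{eq:start} holds. Steps 4 and 5 do not involve $\kappa$, so \eqref{eq:final} holds as well, and the rate of $\Cc_0$ is less than $R$ for large $N$.
\end{IEEEproof}

We now specialize to the channel considered in \cite{mgcw},
\begin{equation}\label{eq:fading}
y_k=h_k\sqrt{\snr}\,x_k+z_k,
\end{equation}
where the $z_k$ are independent standard complex Gaussian samples and the fading coefficients $h_k$ are i.i.d., have finite energy and are known to the receiver. Constant fading gives the Gaussian channel.

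\begin{corollary}\label{cor:bicm}
On the channel \eqref{eq:fading}, for every constellation, labeling and signal-to-noise ratio, and for either bit metric in \eqref{eq:bitmetrics}, the capacity of the BICM decoder is
\begin{equation}
\lim_{N\to\infty}\frac1N\sup_{P,\,s>0}\EE\left[\log\frac{\prod_{k,j}q_j(b_j(X_k),Y_k)^s}{\sum_{\xv'}P(\xv')\prod_{k,j}q_j(b_j(x'_k),Y_k)^s}\right],
\end{equation}
where each $Y_k$ includes its fading coefficient. At any higher rate the error probability tends to one.
\end{corollary}

\begin{IEEEproof}
The output $(y,h)$ has the positive density $\pi^{-1}e^{-|y-h\sqrt{\snr}\,x|^2}$ with respect to the product of Lebesgue measure and the fading law, so the channel has common support. The ratio of any two likelihoods is at most $e^\ell$, where $\ell=\max_x|y-h\sqrt{\snr}\,x|^2$. The sums or maxima defining $q_j(0,\cdot)$ and $q_j(1,\cdot)$ have equally many terms, so their ratio lies between $e^{-\ell}$ and $e^\ell$. Hence $\Lambda\leq m\ell$. Since $\ell$ is at most a constant times $|z|^2+|h|^2$, condition \eqref{eq:integrable} holds and Theorem~\ref{th:common} applies.
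\end{IEEEproof}

If the bit log-likelihood ratios are clipped, then $\Lambda$ is bounded. Above the capacity of the resulting decoder, the probability of correct decoding then vanishes exponentially.

\section{Capacity of the BICM Decoder: Discrete Channels with Zero Transitions}
\label{sec:zeros}

In this section $\Yc$ is finite and the channel is arbitrary. We denote the smallest positive transition probability by $\pmin$, and fix $L>0$ with $\Lambda\leq L$. Given a transmitted word $\xv$, we consider only outputs $\yv$ of positive probability.

When some transitions are zero, a competitor may stay just below the transmitted word and yet be unable to overtake it. Inequality \eqref{eq:gain} then fails. We will obtain a constant margin instead of a linear one.

\subsection{Independence of the error probability}

For an event in a product of $N\geq2$ finite probability spaces, the {\em influence} of coordinate $k$ is the probability that the line through a random point in direction $k$ meets both the event and its complement. By the theorem of Bourgain, Kahn, Kalai, Katznelson and Linial \cite{bkkkl}, there is an absolute constant $c_0>0$ such that every event of probability $\theta$ has a coordinate of influence at least
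\begin{equation}\label{eq:bkkkl}
c_0\,\theta(1-\theta)\frac{\log N}N.
\end{equation}
The theorem is stated for $[0,1]^N$; the finite case follows on representing the atoms of each factor by intervals.

Let $e_T=\PP[g_T(\Ym)\geq0]$, and let $\Inf_k(T)$ be the influence of coordinate $k$ on the event $\{g_T\geq0\}$. Suppose that a line in direction $k$ meets both this event and its complement. By \eqref{eq:key}, $g_\Tk<0$ on the whole line, whereas $g_T\geq0$ on a part of it of conditional probability at least $\pmin$. Therefore
\begin{equation}\label{eq:influence}
e_T-e_\Tk\geq\pmin\Inf_k(T).
\end{equation}

\begin{theorem}\label{th:epsilon}
For every discrete memoryless channel, every metric and every $0<\epsilon<1$, there is a positive sequence $\epsilon_N\to0$ such that
\begin{equation}
\log A(N,\epsilon)\leq\log A(N,\epsilon_N)+o(N).
\end{equation}
In particular, $\Cq(\epsilon)=\Cq$ for all $0<\epsilon<1$.
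\end{theorem}

\begin{IEEEproof}
Apply Lemma~\ref{lem:expurgate} to a code of size $A(N,\epsilon)$, and fix a transmitted word of the subcode. We have $1-e_T\geq\kappa$ for every $T$. By \eqref{eq:bkkkl} and \eqref{eq:influence}, some $k$ satisfies
\begin{equation}
e_\Tk\leq e_T\Bigl(1-c_0\kappa\pmin\frac{\log N}N\Bigr).
\end{equation}
Put $\gamma=(\log N)^{-1/2}$ and take $N$ large. After $\lfloor\gamma N\rfloor\geq\gamma N/2$ such steps we have a set $T(\xv)$ with
\begin{equation}
e_{T(\xv)}\leq\epsilon_N\eqdef\exp\bigl(-\tfrac12c_0\kappa\pmin\sqrt{\log N}\bigr).
\end{equation}
The first part of Lemma~\ref{lem:shorten} gives $A(N,\epsilon_N)\geq\kappa(N+1)^{-M}e^{-N\nu(\gamma)}A(N,\epsilon)$, and $\nu(\gamma)\to0$.
\end{IEEEproof}

This proof does not use the finiteness of $\Delta_{ab}$. It also covers metrics for which $q(x,y)=0$ at some pairs with $p(y|x)=0$.

\subsection{Rational metrics and binary inputs}

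The error probability in Theorem~\ref{th:epsilon} decays too slowly for the converse of \cite{sbconverse}, so a further argument is needed. Define
\begin{equation}
\bar\Delta_{ab}\eqdef\max\{\Delta_{ab}(y):p(y|a)>0\}.
\end{equation}
A {\em cycle} is a cyclic sequence of $r\geq2$ distinct input symbols $a_1,\dotsc,a_r$. Its {\em gain} is $\bar\Delta_{a_1a_2}+\bar\Delta_{a_2a_3}+\dotsb+\bar\Delta_{a_ra_1}$.

\begin{theorem}\label{th:cycles}
Suppose that no two cycles have gains of opposite signs whose ratio is irrational. Then \eqref{eq:main} holds.
\end{theorem}

\begin{IEEEproof}
We first note that, for some $\eta>0$, no finite sum of gains, with repetitions allowed, lies in $(-\eta,0)$. This is clear if all gains are nonnegative or all are nonpositive. If both signs occur, the hypothesis makes the finitely many gains integer multiples of one positive number, and the claim follows again. We decrease $\eta$, if necessary, so that it is at most every nonzero value of $\bar\Delta_{ab}-\Delta_{ab}(y)$ with $p(y|a)>0$. The constant $\eta$ does not depend on $N$.

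By Theorem~\ref{th:epsilon} and Lemma~\ref{lem:expurgate}, it suffices to bound the rate of constant-composition codes $\Cc$ of distinct words with maximal error probability at most $\epsilon_N$, for a positive sequence $\epsilon_N\to0$. Fix $0<\gamma\leq\frac14$ and a transmitted word $\xv\in\Cc$, and let $N$ be large.

{\em Step 1: a constant margin with high probability.} Suppose that $-\eta<g_T(\yv)<0$, and let $\xv'$ attain the maximum in \eqref{eq:gT}. As $\xv$ and $\xv'$ have the same composition, the directed multigraph on $\Xc$ with edges $x_k\to x'_k$ has equal in-degree and out-degree at each vertex. It decomposes into loops and cycles, so $\sum_k\bar\Delta_{x_kx'_k}$ is a sum of gains and cannot equal $g_T(\yv)$. Hence some position $k$ has
\begin{equation}
\Delta_{x_kx'_k}(y_k)\leq\bar\Delta_{x_kx'_k}-\eta.
\end{equation}
Replacing $y_k$ by an output that attains $\bar\Delta_{x_kx'_k}$ makes $g_T$ positive. The line through $\yv$ in direction $k$ thus meets both $\{g_T\geq0\}$ and its complement. By the union bound and \eqref{eq:influence},
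\begin{equation}\label{eq:nearties}
\PP[-\eta<g_T<0]\leq\sum_{k=1}^N\Inf_k(T)\leq\frac N\pmin\max_k(e_T-e_\Tk).
\end{equation}

Start from $T=\emptyset$ and add, $\lfloor\gamma N\rfloor$ times, a position that attains the maximum in \eqref{eq:nearties}. The decrements of $e_T$ sum to at most $\epsilon_N$, so one of them is at most $2\epsilon_N/(\gamma N)$. Let $T_1$ be the set just before that step. Then $|T_1|\leq\gamma N$ and
\begin{equation}\label{eq:delta}
\PP[g_{T_1}>-\eta]\leq\epsilon_N+\frac{2\epsilon_N}{\gamma\pmin}\leq\delta_N\eqdef\frac{3\epsilon_N}{\gamma\pmin}.
\end{equation}
We may assume that $\delta_N\leq\frac12$.

{\em Step 2: the mean violation of the margin.} For $T\supseteq T_1$, put $f_T=(g_T+\eta)^+$ and $u_T=\EE[f_T]$. By \eqref{eq:key} and \eqref{eq:delta}, $\PP[f_T>0]\leq\delta_N$. The Cauchy--Schwarz inequality gives $u_T^2\leq\delta_N\EE[f_T^2]$, and hence
\begin{equation}\label{eq:varlower}
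\Var f_T\geq\frac{u_T^2}{2\delta_N}.
\end{equation}

Let $f_T^{(k)}$ be the minimum of $f_T$ over $y_k$, the other outputs being fixed. Then $0\leq f_T-f_T^{(k)}\leq2L$, and \eqref{eq:key} gives $f_T^{(k)}\geq f_\Tk$. By the Efron--Stein inequality \eqref{eq:es},
\begin{equation}\label{eq:varupper}
\Var f_T\leq2L\sum_{k=1}^N\EE\bigl[f_T-f_T^{(k)}\bigr]\leq2L\sum_{k=1}^N(u_T-u_\Tk).
\end{equation}
Comparing \eqref{eq:varlower} and \eqref{eq:varupper}, we find a position $k$ with $u_T-u_\Tk\geq u_T^2/(4L\delta_NN)$. Unless $u_\Tk=0$, in which case we stop, this implies
\begin{equation}
\frac1{u_\Tk}\geq\frac1{u_T}+\frac1{4L\delta_NN}.
\end{equation}
After at most $\lfloor\gamma N\rfloor$ such steps from $T_1$, we reach a set $T(\xv)$ of size at most $2\gamma N$ with $u_{T(\xv)}\leq8L\delta_N/\gamma$. This bound does not depend on the initial value $u_{T_1}$.

Lemma~\ref{lem:shorten} now applies with $2\gamma$ in place of $\gamma$ and with $\beta=8L\delta_N/(\gamma\eta)\to0$. It gives $\frac1N\log|\Cc|\leq\Cinf+\nu(2\gamma)+o(1)$. Letting $\gamma\to0$ and using \eqref{eq:direct} completes the proof.
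\end{IEEEproof}

The hypothesis can be checked directly in the following cases.

\begin{corollary}\label{cor:cases}
The Csisz\'ar--Narayan conjecture and the strong converse hold for a discrete memoryless channel under any one of these conditions:
\begin{enumerate}
\item the additive metric takes rational values, up to a common factor;
\item some output has positive probability under every input;
\item the input is binary.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
In the first case, the ratio of any two nonzero gains is rational. In the second, let $y_0$ be such an output. Then $\bar\Delta_{ab}\geq\Delta_{ab}(y_0)$, and the values $\Delta_{ab}(y_0)$ sum to zero around a cycle, so no gain is negative. In the third there is only one cycle.
\end{IEEEproof}

The first case includes every BICM decoder with fixed-point log-likelihood ratios, and it removes the hypothesis of error probability $o(1/N)$ from the converse in \cite{sbconverse}. The third includes the example of \cite{counter}, for which the single-letter LM rate is not the capacity.

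\subsection{Almost every metric}

The metrics excluded from Theorem~\ref{th:cycles} can have positive measure. A monotonicity argument covers almost all of them.

\begin{theorem}\label{th:generic}
For every discrete memoryless channel, \eqref{eq:main} holds for Lebesgue-almost every additive metric $d=\log q\in\mathbb R^{\Xc\times\Yc}$.
\end{theorem}

\begin{IEEEproof}
By Corollary~\ref{cor:cases} we may assume that $|\Yc|\geq2$. Write ${\sf C}^\infty(d)$ for $\Cinf$, and let $\Cbar(d)=\limsup_N\frac1N\log A(N,\frac12)$. By Theorem~\ref{th:epsilon}, this upper limit is the same for every $\epsilon$ in place of $\frac12$. It therefore suffices to prove that $\Cbar(d)\leq{\sf C}^\infty(d)$ almost everywhere.

Fix $\delta>0$. Define the channel $r(y|x)=e^{-\delta}p(y|x)+(1-e^{-\delta})/|\Yc|$ and the additive metric $d_0=\log r$, which is finite and nonzero. We claim that
\begin{equation}\label{eq:monotone}
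{\sf C}^\infty(d+\tau d_0)\geq\Cbar(d)-\delta\qquad\text{for all }d\text{ and all }\tau>0.
\end{equation}
By Theorem~\ref{th:epsilon} and Lemma~\ref{lem:expurgate}, along a subsequence of lengths there are codes $\Cc$ of distinct words with rate tending to $\Cbar(d)$ and maximal error probability $\epsilon_N\to0$ under $d$. Take $P$ uniform on $\Cc$ and $s=1/\tau$, and let $\bar r(\yv)=\sum_{\xv}P(\xv)r(\yv|\xv)$. The $s$-th power of the metric $e^{d+\tau d_0}$ is $q^sr$. With $g_\emptyset$ computed for $d$ and the transmitted word, the GMI of the new metric is thus at least
\begin{align}
\EE\left[\log\frac{r(\Ym|\Xm)}{\bar r(\Ym)}\right]-s\,\EE[g_\emptyset^+]
&\geq I(\Xm;\Ym)-N\delta-sLN\epsilon_N\nonumber\\
&\geq(1-\epsilon_N)\log|\Cc|-\log2-N\delta-sLN\epsilon_N.
\end{align}
The first inequality uses $r(\yv|\xv)\geq e^{-N\delta}p(\yv|\xv)$, $-\EE[\log\bar r(\Ym)]\geq H(\Ym)$ and $g_\emptyset\leq LN$. The second is Fano's inequality. Dividing by $N$ proves \eqref{eq:monotone}.

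Let ${\cal E}_\delta=\{d:\Cbar(d)>{\sf C}^\infty(d)+2\delta\}$. This set is Borel, since $A(N,\frac12)$ depends on $d$ only through the signs of finitely many linear forms, and ${\sf C}^\infty$ is a supremum of continuous functions. If $d+\tau d_0\in{\cal E}_\delta$ with $\tau>0$, then \eqref{eq:monotone} gives $\Cbar(d+\tau d_0)>\Cbar(d)+\delta$. As $0\leq\Cbar\leq\log M$, each line parallel to $d_0$ contains only finitely many points of ${\cal E}_\delta$. By Fubini's theorem ${\cal E}_\delta$ is a null set, and so is the union of these sets over $\delta=1,\frac12,\frac13,\dotsc$.
\end{IEEEproof}

\section{Conclusions}
\label{sec:conclusions}

The achievability theorem of \cite{mgcw} becomes tight when it is applied to blocks of symbols and the input distribution is optimized. On Gaussian and fading channels, no code can exceed the resulting rate with the BICM decoder, even if any fixed error probability below one is tolerated. The same holds for every integrable metric on a finite-input channel with common support, and on discrete channels for rational metrics, for binary inputs and for almost every real metric. The formula is multi-letter, and we give neither a single-letter expression nor a bound on its speed of convergence.

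We have not proved the Csisz\'ar--Narayan conjecture in full. For finite real additive metrics, a counterexample would need at least three inputs, no output reachable from all of them, and two cycles whose gains have opposite signs and irrational ratio. It would also have to lie in the null set of Theorem~\ref{th:generic}. In that situation sums of gains accumulate at zero from below, and the proof of Theorem~\ref{th:cycles} yields no constant margin. Metrics $q$ that take the value zero, as the bit metrics \eqref{eq:bitmetrics} may on channels with zero transitions, are not covered by our capacity formula either, because \eqref{eq:varupper} requires bounded differences. Theorem~\ref{th:epsilon} still shows that the $\epsilon$-capacity is constant in both cases, provided that $q(x,y)>0$ whenever $p(y|x)>0$.

\begin{thebibliography}{99}

\bibitem{zehavi} E. Zehavi, ``8-PSK trellis codes for a Rayleigh channel,'' {\em IEEE Trans. Commun.}, vol.~40, no.~5, 1992.

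\bibitem{caire} G. Caire, G. Taricco, and E. Biglieri, ``Bit-interleaved coded modulation,'' {\em IEEE Trans. Inf. Theory}, vol.~44, no.~3, 1998.

\bibitem{mgcw} A. Martinez, A. Guill\'en i F\`abregas, G. Caire, and F. Willems, ``Bit-interleaved coded modulation revisited: A mismatched decoding perspective,'' arXiv:0805.1327, 2008.

\bibitem{shaping} A. Guill\'en i F\`abregas and A. Martinez, ``Shaping bits,'' arXiv:1001.3036, 2010.

\bibitem{bocherer} G. B\"ocherer, ``Achievable rates for shaped bit-metric decoding,'' arXiv:1410.8075, 2014.

\bibitem{mpag} A. Martinez, L. Peng, A. Alvarado, and A. Guill\'en i F\`abregas, ``Improved information rates for bit-interleaved coded modulation,'' in {\em Proc. IEEE Int. Symp. Inf. Theory}, 2015.

\bibitem{hui} J. Y. N. Hui, ``Fundamental issues of multiple accessing,'' Ph.D. dissertation, MIT, 1983.

\bibitem{ck} I. Csisz\'ar and J. K\"orner, ``Graph decomposition: A new key to coding theorems,'' {\em IEEE Trans. Inf. Theory}, vol.~27, no.~1, 1981.

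\bibitem{ganti} A. Ganti, A. Lapidoth, and \.I. E. Telatar, ``Mismatched decoding revisited: General alphabets, channels with memory, and the wide-band limit,'' {\em IEEE Trans. Inf. Theory}, vol.~46, no.~7, 2000.

\bibitem{cn} I. Csisz\'ar and P. Narayan, ``Channel capacity for a given decoding metric,'' {\em IEEE Trans. Inf. Theory}, vol.~41, no.~1, 1995.

\bibitem{lapidoth} A. Lapidoth, ``Mismatched decoding and the multiple-access channel,'' {\em IEEE Trans. Inf. Theory}, vol.~42, no.~5, 1996.

\bibitem{smg} J. Scarlett, A. Martinez, and A. Guill\'en i F\`abregas, ``Multiuser random coding techniques for mismatched decoding,'' {\em IEEE Trans. Inf. Theory}, vol.~62, no.~7, 2016.

\bibitem{counter} J. Scarlett, A. Somekh-Baruch, A. Martinez, and A. Guill\'en i F\`abregas, ``A counter-example to the mismatched decoding converse for binary-input discrete memoryless channels,'' arXiv:1508.02374, 2015.

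\bibitem{kg} E. Asadi Kangarshahi and A. Guill\'en i F\`abregas, ``A single-letter upper bound to the mismatch capacity,'' arXiv:2004.01785, 2020.

\bibitem{sbmulti} A. Somekh-Baruch, ``A single-letter upper bound on the mismatch capacity via multicast transmission,'' arXiv:2007.14322, 2020.

\bibitem{sbgeneral} A. Somekh-Baruch, ``A general formula for the mismatch capacity,'' arXiv:1309.7964, 2013.

\bibitem{survey} J. Scarlett, A. Guill\'en i F\`abregas, A. Somekh-Baruch, and A. Martinez, ``Information-theoretic foundations of mismatched decoding,'' {\em Found. Trends Commun. Inf. Theory}, vol.~17, no.~2--3, 2020.

\bibitem{sbconverse} A. Somekh-Baruch, ``Converse theorems for the DMC with mismatched decoding,'' arXiv:1805.10695, 2018.

\bibitem{molina} F. Molina and A. Guill\'en i F\`abregas, ``Mismatch capacity under stochastic decoding,'' arXiv:2604.17964, 2026.

\bibitem{scarlett} J. Scarlett, ``Diagnosing the refuted mismatched decoding converse for binary-input channels,'' arXiv:2609.28109, 2026.

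\bibitem{kkl} J. Kahn, G. Kalai, and N. Linial, ``The influence of variables on Boolean functions,'' in {\em Proc. 29th IEEE Symp. Found. Comput. Sci.}, 1988, pp.~68--80.

\bibitem{ahlswede} R. Ahlswede, ``An elementary proof of the strong converse theorem for the multiple-access channel,'' {\em J. Combin. Inform. System Sci.}, vol.~7, no.~3, 1982.

\bibitem{kaplan} G. Kaplan and S. Shamai, ``Information rates and error exponents of compound channels with application to antipodal signaling in a fading environment,'' {\em AE\"U}, vol.~47, no.~4, 1993.

\bibitem{blm} S. Boucheron, G. Lugosi, and P. Massart, {\em Concentration Inequalities: A Nonasymptotic Theory of Independence}. Oxford Univ. Press, 2013.

\bibitem{bkkkl} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson, and N. Linial, ``The influence of variables in product spaces,'' {\em Israel J. Math.}, vol.~77, pp.~55--64, 1992.

\end{thebibliography}

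\end{document}
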